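\documentclass[10pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\U}{\mathcal U}\newcommand{\M}{\mathfrak M}\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\mathbf d}\newcommand{\e}{\mathbf e}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tan}{Tan}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\im}{Im}

\title{\normalfont\scshape The density problem in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph*{Abstract}
We determine the dimensions in which Preiss's theorem holds in $\HH^n$ with the Kor\'anyi distance. If $m\le 2$ or $m\ge n+2$, every measure with $m$-density has a unique flat tangent almost everywhere. For each $3\le m\le n+1$ we construct a measure with $m$-density whose tangents are flat and almost nowhere unique.

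\section{Introduction}

In Euclidean space the mass of small balls is enough to detect rectifiability:

\begin{theorem}[Preiss, \cite{P}]
Let $\phi$ be a Radon measure on $\R^n$. If at $\phi$-almost every $x$ the mass of the ball of centre $x$ and radius $r$, divided by $r^m$, has a positive finite limit as $r\to0$, then $\phi$ is $m$-rectifiable.
\end{theorem}

Three facts are combined here. The exponent is an integer, by a theorem of J.~Marstrand. The tangent measures are flat, which is Preiss's contribution. Finally, flat tangents are almost everywhere unique, by the criterion of Marstrand and P.~Mattila. We refer to \cite{DL} for all three.

This paper concerns the same question in $\HH^n$. A Radon measure $\phi$ has \emph{$m$-density} if
\[
0<\Theta^m(\phi,x):=\lim_{r\to0}r^{-m}\phi(B_r(x))<\infty\qquad\text{for $\phi$-almost every }x,
\]
where $B_r(x)$ is the Kor\'anyi ball. It is \emph{$\mathscr P_m$-rectifiable} \cite{M2,AM1} if, at almost every point, its lower and upper $m$-densities are positive and finite and all its tangents are Haar measures of one homogeneous subgroup. G.~Antonelli and A.~Merlo \cite{AM1} proved that such measures have $m$-density. The density problem asks for the converse.

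V.~Chousionis and J.~Tyson \cite{CT} showed that $m$ must be an integer. The closest work to ours is that of Merlo \cite{M1}, who proved that tangents are flat when $m=2n+1$; together with \cite{M2} this solves the problem in codimension one. In $\HH^1$ the answer is positive for every $m$, by these papers, the work of Chousionis, V.~Magnani and Tyson \cite{CMT}, and the Marstrand--Mattila criterion of \cite{AM2}. Merlo, M.~Mourgoglou and C.~Puliatti \cite{MMP} settled codimension one in the parabolic space, and showed that there the answer changes if the Kor\'anyi norm is replaced by the box norm. To our knowledge, for $n\ge2$ the dimensions $1\le m\le 2n$ had remained open. We settle all of them.

\begin{theorem}\label{main}
Let $1\le m\le 2n+2$. All measures with $m$-density in $\HH^n$ are $\mathscr P_m$-rectifiable if and only if $m\le2$ or $m\ge n+2$.
\end{theorem}

The two implications are made precise below. We write $\m_W$ for the Haar measure of a homogeneous subgroup $W$ with $\m_W(B_1(0))=1$, and we call such measures \emph{flat}.

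\begin{theorem}\label{positive}
Suppose that $m\le2$ or $m\ge n+2$, and that $\phi$ has $m$-density. For $\phi$-almost every $x$ there is a homogeneous subgroup $W(x)$ of Hausdorff dimension $m$ such that
\[
\Tan_m(\phi,x)=\{\Theta^m(\phi,x)\,\m_{W(x)}\}.
\]
\end{theorem}

For $n+2\le m\le 2n+1$, uniqueness of flat tangents and positive lower density characterise $C^1_\HH$-rectifiability \cite[Theorem 3.15]{MSSC}. Hence $\phi$ is carried by countably many $C^1_\HH$-regular surfaces of codimension $2n+2-m$. Thus the main results of \cite{M1} hold in every codimension up to $n$, which is the whole range in which these surfaces are defined.

\begin{theorem}\label{negative}
If $3\le m\le n+1$, there is a nonzero Radon measure $\phi$ on $\HH^n$ such that, at $\phi$-almost every point, the $m$-density equals $1$, all tangents are flat, and there is more than one tangent.
\end{theorem}

By locality of tangents this measure is singular with respect to every $\mathscr P_m$-rectifiable measure. It also shows that the Marstrand--Mattila criterion fails in $\HH^n$ for $n\ge2$ if no condition is placed on the tangent subgroups.

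Let us outline the proofs. Both \cite{P} and \cite{M1} rest on the fact that a uniform measure which is flat at infinity is flat; see \cite{Pi} for a recent Euclidean proof. We do not know this in higher codimension, and we replace it by a topological statement.

In Section \ref{s:inf} we prove that every uniform measure has a unique tangent at infinity, and that vertical flat measures are isolated among uniform cones. These two results hold in all dimensions. In Section \ref{s:holes} we show, in the range of Theorem \ref{positive}, that the support of a uniform measure which is flat at infinity meets every coset of every complementary subgroup. This prevents the projections of $\phi$ from losing area as the scale decreases. In Section \ref{s:unique} we select an extremal flat tangent and show that any departure from it would cause such a loss. Projections also drive the argument of Marstrand and Mattila, but here flatness and uniqueness are obtained together.

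A vertical subgroup has a horizontal complement exactly when $m\ge n+2$. Below this threshold a surface can be tilted without changing its area: a normal oscillation lengthens its horizontal curves, while a rotation of the oscillation along the vertical direction shortens the vertical ones. In Section \ref{s:example} we iterate this corrugation, in the manner of J.~Nash \cite{N}, and obtain Theorem \ref{negative}.

\section*{Notation}
\begin{tabular}{ll}
$B_r(x)$, $D_\lambda$ & closed Kor\'anyi ball, intrinsic dilation,\\
$\phi_{x,r}$ & the normalised blowup $A\mapsto r^{-m}\phi(x*D_rA)$,\\
$\Tan_m(\phi,x)$ & the weak limit points of $\phi_{x,r}$ as $r\to0$,\\
$\U(m)$, $\M(m)$ & $m$-uniform measures, flat measures of dimension $m$,\\
$S_\mu$ & the support of $\mu$,\\
$\dd$ & a fixed metric inducing weak convergence of Radon measures.
\end{tabular}

\section{Preliminaries}

\subsection{The group and its uniform measures}
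We identify $\HH^n$ with $\C^n\times\R$, put $\omega(z,z')=\im\sum_j\bar z_jz'_j$, and use
\[
(z,t)*(z',t')=(z+z',\,t+t'+2\omega(z,z')),\qquad \|(z,t)\|^4=|z|^4+t^2,\qquad d(x,y)=\|x^{-1}*y\|.
\]
The contact form is $\theta=dt-2\omega(z,dz)$. A homogeneous subgroup $W$ of Hausdorff dimension $m$ is either \emph{horizontal}, $W=V\times\{0\}$ with $V$ an isotropic real $m$-plane, or \emph{vertical}, $W=V\times\R$ with $\dim V=m-2$. Once $V$ is given, we write $z=v+u$ with $v\in V$ and $u\in V^\perp$. The degree of a polynomial is counted with $t$ of weight two.

A measure $\mu$ belongs to $\U(m)$ if $0\in S_\mu$ and $\mu(B_r(x))=r^m$ for all $x\in S_\mu$ and $r>0$. It is a \emph{cone} if $\mu_{0,r}=\mu$ for all $r$. Its \emph{tangents at infinity} are the limit points of $\mu_{0,r}$ as $r\to\infty$. Since $\U(2n+2)$ consists of one flat measure, we assume from now on that $m\le 2n+1$.

\begin{proposition}[{\cite[Section 2]{M1}, \cite[Section 2]{AM2}}]\label{known}
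\leavevmode
\begin{itemize}
\item[(i)] $\U(m)$ is compact, and weak convergence in $\U(m)$ implies local Hausdorff convergence of the supports.
\item[(ii)] Each $\mu\in\U(m)$ is the centred Hausdorff measure $\mathcal C^m$ restricted to $S_\mu$.
\item[(iii)] Let $\phi$ have $m$-density. Then $\phi$ satisfies the Lebesgue differentiation theorem. For $\phi$-almost every $x$, the set $\Tan_m(\phi,x)$ is a nonempty subset of $\Theta^m(\phi,x)\,\U(m)$, and it contains $\nu_{y,r}$ whenever it contains $\nu$, $y\in S_\nu$ and $r>0$.
\end{itemize}
\end{proposition}

By (ii), if $\mu,\nu\in\U(m)$ and $S_\mu\subseteq S_\nu$, then $\mu\le\nu$ and so $\mu=\nu$. Define
\[
K_r(x,y)=\frac{e^{-d(x,y)^4/r^4}}{\Gamma(1+m/4)\,r^m},\qquad F^\mu_r(x)=\int K_r(x,y)\,d\mu(y).
\]
Adapting an argument of B.~Kirchheim and Preiss \cite{KP}, it is proved in \cite[Section 3]{CT} that $F_r^\mu$ is entire and
\begin{equation}\label{support}
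S_\mu=\{x:F^\mu_r(x)=1\text{ for all }r>0\}.
\end{equation}
If $S_\mu$ contains a relatively open piece of a coset of an $m$-dimensional homogeneous subgroup, it therefore contains the whole coset, and $\mu$ is flat.

Write $F_1^\mu=1+\sum_{j\ge1}p_j^\mu$, with $p_j^\mu$ homogeneous of degree $j$. The polynomials $p_j^\mu$ depend continuously on $\mu\in\U(m)$. As $r\to\infty$,
\begin{equation}\label{taylor}
F_r^\mu(x)=1+\sum_{j=1}^Nr^{-j}p_j^{\mu_{0,r}}(x)+O(r^{-N-1}),
\end{equation}
uniformly in $\mu$ and locally uniformly in $x$. For a vertical $W$ with $V\neq0$, integration in $t$ gives
\begin{equation}\label{flatF}
F_r^{\m_W}(x)=f(|u|/r),\qquad f(s):=\int_Ve^{-(|v|^2+s^2)^2}dv\Big/\int_Ve^{-|v|^4}dv .
\end{equation}
For a horizontal $W$, the polynomial $p_2^{\m_W}$ is a negative multiple of $\int_V(2|u|^2|v'|^2+4\omega(u,v')^2)e^{-|v'|^4}dv'$. In both cases
\begin{equation}\label{p2}
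p_2^{\m_W}(x)=-Q_W(u),\qquad Q_W\text{ positive definite on }V^\perp .
\end{equation}

\subsection{Regular points}
By \eqref{support}, $S_\mu$ is a real analytic set. Fix an analytic Whitney stratification, and let $M$ be a connected stratum that is open in $S_\mu$. If $\theta|_M=0$, we call $M$ \emph{horizontal} and all its points \emph{regular}. Otherwise the regular points of $M$ are those where $\theta|_M\ne0$.

At a regular point $x$ put $V_x=dz(T_xM\cap\ker\theta)$. The blowups of $M$ converge to $W_x=V_x\times\{0\}$ in the first case and to $W_x=V_x\times\R$ in the second. Hence $\Tan_m(\mu,x)=\{\m_{W_x}\}$, and $\dim M$ is $m$ or $m-1$ respectively.

Define the \emph{area} of $M$ by giving unit volume to a frame of horizontal vectors with orthonormal $z$-components, completed in the second case by a vector on which $\theta=1$. The area has constant $m$-density, so by differentiation $\mu$ is a constant multiple of it on the regular set.

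The remaining points of $S_\mu$ lie in countably many submanifolds that have dimension at most $m-2$ or, by Whitney's condition (a), are horizontal of dimension $m-1$. They form an $\mathcal H^m$-null and $\mu$-null set. If $m>n$, there are no horizontal open strata.

The next proposition is proved in Appendix \ref{app}.

\begin{proposition}\label{local}
A measure $\mu\in\U(m)$ is flat in each of the following cases.
\begin{itemize}
\item[(a)] An open piece of a horizontal open stratum has zero curvature for the metric $|dz|^2$.
\item[(b)] $W_x$ is constant on a nonempty open set of regular points, and either $W_x$ is horizontal or $m\ge n+2$.
\item[(c)] $m=2$ and $W_x$ is vertical at some regular point.
\end{itemize}
\end{proposition}

\begin{corollary}\label{low}
All $1$-uniform measures and all $2$-uniform cones are flat.
\end{corollary}

\begin{proof}
The first claim follows from (a). For the second, by (c) we may assume that there is a horizontal open stratum. The generator of the dilations is tangent to it, and $\theta$ takes the value $2t$ on this generator. So $t=0$ on the stratum, which is then locally a two-dimensional Euclidean cone, and (a) applies.
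\end{proof}

In the range of Theorem \ref{positive} we let $\M^*$ be the set of horizontal flat measures if $m\le2$, and $\M^*=\M(m)$ if $m\ge n+2$.

\section{Uniqueness and rigidity of the tangent at infinity}\label{s:inf}

The purpose of this section is to prove:

\begin{theorem}\label{gap}
Let $m\le2$ or $m\ge n+2$. There is $\eps_0>0$ such that, if $\mu\in\U(m)$ and $\dd(\mu_{0,r},\M^*)\le\eps_0$ for all large $r$, then $\mu_{0,r}$ converges to an element of $\M^*$ as $r\to\infty$.
\end{theorem}

It follows at once from Corollary \ref{low} and the next two propositions.

\subsection{The tangent at infinity is a cone}

\begin{proposition}
For any $m$, every $\mu\in\U(m)$ has exactly one tangent at infinity, and it is a cone.
\end{proposition}

\begin{proof}
Let $I_N$ be the space of polynomials of degree at most $N$ that vanish on $S_\mu$. Let $Y$ be the common real zero set of the leading homogeneous parts of the elements of $\bigcup_NI_N$. It is invariant under dilations. If $\nu=\lim\mu_{0,r_i}$ with $r_i\to\infty$, then $S_\nu\subseteq Y$. It suffices to prove the opposite inclusion.

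Fix $N$. There is a finite subset of $S_\mu$ such that a polynomial of degree at most $N$ belongs to $I_N$ as soon as it vanishes on this subset. By \eqref{support} and \eqref{taylor}, the polynomial $\sum_{j\le N}r^{-j}p_j^{\mu_{0,r}}$ is therefore at distance $O(r^{-N-1})$ from $I_N$. Composing with $D_r$, we find that $\sum_{j\le N}p_j^{\mu_{0,r}}$ is at distance $O(r^{-1})$ from $I_N\circ D_r$.

Choose a basis of $I_N$ whose leading parts are linearly independent. The spaces $I_N\circ D_r$ converge in the Grassmannian to the span of these leading parts. Hence $\sum_{j\le N}p_j^\nu$ vanishes on $Y$ for every $N$, that is, $F_1^\nu=1$ on $Y$. The same applies to each $\nu_{0,s}$, so $Y\subseteq S_\nu$ by \eqref{support}.
\end{proof}

\subsection{Vertical flat measures are isolated among cones}

We use the following Euclidean result of Preiss (\cite[Theorem 3.14, Corollary 3.16]{P}; see also \cite[Chapter 6]{DL}). There is $\eta_0>0$ such that a Euclidean $k$-uniform measure on $\R^{2n}$ is flat whenever its support lies in $\{|u|\le\eta_0|v|\}$ for some $k$-plane $V$.

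\begin{proposition}
Let $3\le m\le 2n+1$. A cone $\nu\in\U(m)$ that is sufficiently close to a vertical flat measure is flat.
\end{proposition}

\begin{proof}
Put $k=m-2$ and $S=S_\nu$. Since $\nu$ is a cone, \eqref{support} says that $S$ is the common zero set of the $p_j^\nu$. Thus $S$, and with it $\nu$, is invariant under $(z,t)\mapsto(-z,t)$.

\emph{Step 1: $S$ contains the vertical axis.} We argue along a sequence of cones converging to a vertical $\m_{W_0}$, and omit the index. As in \cite{M1}, $S$ lies in the quadric $p_2^\nu=Q(z)+\mathcal Tt=0$. Let $V$ be spanned by the eigenvectors of the $k$ largest eigenvalues of $Q$. By \eqref{p2}, $V\times\R\to W_0$ and
\begin{equation}\label{thin}
|u|\le\eta|v|\quad\text{on }S\cap\{\mathcal Tt\le0\},\qquad\text{with }\eta\to0 .
\end{equation}
Choose $p=(0,\pm1)$ in $\{\mathcal Tt\le0\}$, and let $x\in S$ be nearest to $p$. Then $\delta=d(x,p)\to0$.

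Suppose that $\delta>0$ along a subsequence. By \eqref{thin}, every limit of $\nu_{x,\delta}$ is supported in $W_0$, and so equals $\m_{W_0}$. But $D_{1/\delta}(x^{-1}*p)$ accumulates at a point of $W_0$ whose distance from the support is $1$, which is absurd. So eventually $p\in S$. This forces $\mathcal T=0$, and then both signs are allowed. Hence $S$ contains the axis, and \eqref{thin} holds on all of $S$.

\emph{Step 2: the tangent at $(0,1)$.} In the blowup at $(0,1)$ with scale $r$, the dilation by $\sqrt{1+sr^2}$ converges to the vertical translation by $s$. So a tangent of $\nu$ at $(0,1)$ has the form $\sigma\otimes dt$. For $z\in S_\sigma$, \eqref{support} gives $\int e^{-|z-z'|^4/r^4}d\sigma(z')=cr^k$ for all $r$. By uniqueness of the Laplace transform, $\sigma$ is a multiple of a Euclidean $k$-uniform measure. By \eqref{thin} and Preiss's result its support is a $k$-plane, which from now on we call $V$. Put $W=V\times\R$.

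Since $F_r^\nu$ is even in $z$ and equals $1$ on the axis, $F_r^\nu(z,t)=1+H_{r,t}(z)+O(|z|^4)$ for a quadratic form $H_{r,t}$. Evaluating at points of $S$ that tend to $(0,1)$ gives $H_{r,1}|_V=0$ for every $r$. By scaling, $H_{r,t}|_V=0$ for all $t>0$, and by analyticity for all $t\in\R$.

\emph{Step 3: a Caccioppoli inequality.} Put $a=|z|^2$ and $g(z)=\sum_i\omega(e_i,z)^2\le a$, where $(e_i)$ is an orthonormal basis of $V$. For $\Phi(a,t)=e^{-s(a^2+(t-t_0)^2)}$, the facts that $F^\nu_r=1$ on the axis and that $H_{r,t_0}|_V$ has zero trace read
\begin{gather}
\int\Phi\,d\nu=\int\Phi\,d\m_W,\label{id1}\\
\int\big(2k\Phi_a+4|v|^2\Phi_{aa}+8\omega(v,u)\Phi_{at}+4g\Phi_{tt}\big)\,d\nu=0.\label{id2}
\end{gather}
Averaging in $t_0$ with a Gaussian weight gives both identities for $\Phi=e^{-sa^2-t^2/T^2}$ when $s>T^{-2}$. By analyticity they hold for all $s>0$. In particular, $e^{-t^2/T^2}\nu$ and $e^{-t^2/T^2}\m_W$ have the same image under $a$.

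Now $e^{-a}=\frac1{2\sqrt\pi}\int_0^\infty e^{-sa^2}e^{-1/4s}s^{-3/2}ds$, and the integrand of \eqref{id2} has $L^1(\nu)$-norm $O(s^{1/2-k/4})$ for large $s$. So \eqref{id2} also holds for $\Phi=e^{-a-t^2/T^2}$. For this $\Phi$,
\[
\int(2k\Phi_a+4a\Phi_{aa})\,d\nu=\int\Delta_v\Phi\,d\m_W=0 .
\]
Subtracting \eqref{id2} and using $\Phi_{aa}=\Phi$, we obtain $\int|u|^2\Phi\,d\nu=\int(2\omega(v,u)\Phi_{at}+g\Phi_{tt})\,d\nu$. Young's inequality yields
\[
\int|u|^2\Phi\,d\nu\le CT^{-2}\int a\,(1+t^2/T^2)\,\Phi\,d\nu\le C/T .
\]
Letting $T\to\infty$ we get $S\subseteq W$, so $\nu=\m_W$.
\end{proof}

\section{Flatness at infinity excludes holes}\label{s:holes}

In this section and the next, $m\le2$ or $m\ge n+2$. A \emph{complement} of a vertical $W$ is a subgroup $G=L\times\{0\}$ with $L$ isotropic and $L\oplus V=\C^n$. A complement of a horizontal $W$ is a subgroup $G=L\times\R$ with $L\oplus V=\C^n$.

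\begin{theorem}\label{noholes}
Suppose that the tangent at infinity of $\mu\in\U(m)$ is $\m_W\in\M^*$. Then $S_\mu$ meets every coset $x*G$ of every complement $G$ of $W$.
\end{theorem}

By Corollary \ref{low} we may assume $m\ge2$. We first show that $\mu$ is nearly flat at unit scale somewhere. Iterating this, we find a point at which $\mu$ is nearly flat at all scales. At that point a degree modulo $2$ can be followed from small scales to large ones.

\subsection{Flat limits of translates}
Let $\mu$ be as in Theorem \ref{noholes}. Let $\mathcal X$ be the closure of $\{\mu_{x,1}:x\in S_\mu\}$, and let $E_\mu$ be the real span of the $z$-components of the points of $S_\mu$. The first lemma has Euclidean counterparts in \cite{P} and \cite[Section 2]{Pi}.

\begin{lemma}\label{slab}
The coordinate $u$ is bounded on $S_\mu$. Moreover $\nu_{0,r}\to\m_W$ as $r\to\infty$, uniformly for $\nu\in\mathcal X$.
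\end{lemma}

\begin{proof}
By \eqref{taylor} and \eqref{p2}, $r\,p_1^{\mu_{0,r}}(z)\to Q_W(u)$ at each point of $S_\mu$. So these linear functions converge on $E_\mu$ to a linear function $\ell_\mu$, and
\begin{equation}\label{quadric}
r^2(F_r^\mu-1)\to\ell_\mu(z)-Q_W(u)\quad\text{on }E_\mu\times\R .
\end{equation}
The limit vanishes on $S_\mu$, so $\ell_\mu\ge0$ there. Blowing down, we see that $V\subseteq E_\mu$ and $\ell_\mu\ge0$ on $V$. Hence $\ell_\mu|_V=0$, and the equation $Q_W(u)=\ell_\mu(u)$ bounds $u$.

Consequently every limit of $\mu_{x_i,r_i}$, with $x_i\in S_\mu$ and $r_i\to\infty$, is supported in $V\times\R$. If $W$ is vertical, the limit is $\m_W$. If $m=2$, a horizontal surface in $V\times\R$ is locally a coset of $W$. By Proposition \ref{local}(c), the limit is then $\m_W$ or the flat measure of the axis. The second alternative is excluded because each curve $r\mapsto\mu_{x,r}$ is continuous, tends to $\m_W$, and stays near these two measures for $r\ge r_0$, with $r_0$ independent of $x$. The uniform convergence passes to the closure $\mathcal X$.
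\end{proof}

\begin{lemma}\label{translate}
We have $\m_W\in\mathcal X$. In particular, for every $\eps>0$ there is $y\in S_\mu$ with $\dd(\mu_{y,s},\m_W)\le\eps$ for all $s\ge1/2$.
\end{lemma}

\begin{proof}
Choose $\nu\in\mathcal X$ with $\dim E_\nu$ minimal, and let $\mathcal Y$ be the closure of $\{\nu_{x,1}:x\in S_\nu\}$. Every $\nu'\in\mathcal Y$ has $E_{\nu'}\subseteq E_\nu$, and so $E_{\nu'}=E_\nu$. By compactness, each $S_{\nu'}$ contains points of uniformly bounded norm whose $z$-components form a uniformly nondegenerate basis of $E_\nu$. Therefore \eqref{quadric} holds uniformly for $\nu'\in\mathcal Y$, on bounded subsets of $E_\nu\times\R$.

Let $x\in S_\nu$, and let $p\in V\times\R$ be at bounded distance from $x$. The points $x^{-1}*p$ and $x^{-1}$ have the same $u$-coordinate, and the latter lies in the support of $\nu_{x,1}$. The limit in \eqref{quadric} for $\nu_{x,1}$ depends only on $u$, so it vanishes at $x^{-1}*p$. Thus
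\begin{equation}\label{almostone}
F_r^\nu(p)=1+o(r^{-2}),\qquad\text{uniformly in such }p .
\end{equation}

For $w\in W$, let $\Pi(w)=\{w\}$ if $W$ is vertical, and let $\Pi(w)$ be the vertical line through $w$ otherwise. The distance from $\Pi(w)$ to $S_\nu$ is bounded. If not, we rescale by this distance about a nearest point of $S_\nu$. By Lemma \ref{slab} the limit measure is $\m_W$, while the limit of the sets $\Pi(w)$ meets $W$ and has distance $1$ from it, which is absurd.

Choose measurably $p(w)\in\Pi(w)$ at bounded distance from $S_\nu$. Since $\nu_{0,R}\to\m_W$, we have $\|p(w)\|\le R+o(R)$ for $\|w\|\le R$. For $y\in S_\nu$ and large $r$,
\[
\int K_r(p(w),y)\,d\m_W(w)\le f(|u(y)|/r)\le1-c|u(y)|^2/r^2 .
\]
This is \eqref{flatF} in the vertical case; in the horizontal case we discard the vertical part of the distance. Integrate \eqref{almostone} over $w\in W\cap B_R(0)$. For fixed $r$ and $\beta>0$, the points $y\notin B_{(1+\beta)R}(0)$ contribute $o(R^m)$ as $R\to\infty$. Hence
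\[
1-o(r^{-2})\le(1+\beta)^m-cr^{-2}\limsup_{R\to\infty}R^{-m}\int_{B_R(0)}|u|^2d\nu .
\]
Letting $\beta\to0$ and then $r\to\infty$, we find that the upper limit is zero.

By Fubini's theorem there are $x_j\in S_\nu$ with $\int_{B_j(x_j)}|u|^2d\nu\to0$. A limit of $\nu_{x_j,1}$ belongs to $\mathcal X$ and is supported in $V\times\R$. As in Lemma \ref{slab} it is flat, so it equals its tangent at infinity $\m_W$. The last assertion follows from this and the uniform convergence in Lemma \ref{slab}.
\end{proof}

\begin{lemma}\label{point}
For every $\eps'>0$ there is $x\in S_\mu$ with $\dd(\mu_{x,s},\M^*)\le\eps'$ for all $s>0$.
\end{lemma}

\begin{proof}
Assume $\eps'\le\eps_0$. By compactness there is $\eps>0$ such that $\dd(\mu_{y,s},\M^*)\le\eps$ implies $\dd(\mu_{x,s},\M^*)\le\eps'$ for all $x\in S_\mu\cap B_{2s}(y)$. Call a pair $(x,r)$, with $x\in S_\mu$, \emph{rooted} if for every $s\ge r$ there is a \emph{witness} $y\in S_\mu$ with
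\[
d(x,y)\le2s-\sqrt{rs},\qquad\dd(\mu_{y,s},\M^*)\le\eps .
\]
The pair $(0,r)$ is rooted for large $r$. We claim that there is $A$ such that each rooted $(x,r)$ admits a rooted $(x',r/2)$ with $d(x,x')\le Ar$.

Otherwise let $(x_j,r_j)$ be a counterexample for $A=j$, and let $\mu_{x_j,r_j}\to\nu$. We work in the rescaled coordinates. Since $\dd(\nu_{0,s},\M^*)\le\eps'$ for $s\ge1$, Theorem \ref{gap} and Lemma \ref{translate} give $y\in S_\nu$ with $\dd(\nu_{y,s},\M^*)\le\eps/2$ for all $s\ge1/2$. Take points $y_j\to y$ of the rescaled supports, and $s_0\ge1$ with $\sqrt{s_0}-\sqrt{s_0/2}\ge\|y\|+1$.

For large $j$ the pair $(y_j,1/2)$ is rooted. Indeed, $y_j$ is its own witness for $s\le s_0$, and the witnesses of $(0,1)$ serve for $s\ge s_0$. This contradiction proves the claim.

Iteration gives rooted pairs $(x_i,2^{-i}r)$ whose centres converge. Their limit is the required point.
\end{proof}

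\subsection{Proof of Theorem \ref{noholes}}
Let $q$ be the topological dimension of $W$, so that $\dim S_\mu\le q$. We use three standard facts about analytic sets.

First, $S_\mu$ carries a $q$-dimensional fundamental class modulo $2$ \cite{BH}. Hence a compact disc $\Delta$ of dimension $2n+1-q$ with $\partial\Delta\cap S_\mu=\emptyset$ has an intersection number $\iota(\Delta)\in\mathbb Z_2$. It counts transverse intersections, and it is invariant under homotopies that keep $\partial\Delta$ off $S_\mu$. Second, the sets of a bounded subanalytic family have a uniformly bounded number of connected components \cite{DM}. Third, if the sets of such a family lie in $\R^q$ and have dimension less than $q$, their $\beta$-neighbourhoods have volume at most $C\beta$ for $\beta\le1$ \cite[Chapter 5]{YC}.

After a translation, Lemma \ref{point} holds at $x=0$ with $\eps'\le\eps_0$ small. Let $\m_{W_s}\in\M^*$ be nearest to $\mu_{0,s}$, and put $\Delta_s=W_s^\perp\cap B_s(0)$, where the orthogonal complement is taken in $\R^{2n+1}$. The set $D_{1/s}S_\mu$ is close to $W_s$ in $B_2(0)$, and $W_{s'}$ is close to $W_s$ when $s'$ is close to $s$. So $\iota(\Delta_s)$ is defined and locally constant in $s$; call its value $\iota$.

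As $s\to\infty$, we have $D_{1/s}S_\mu\to W$ and $D_{1/s}(x*G)\to G$. For large $s$, the disc $\Delta_s$ can therefore be deformed into a disc in $x*G$ with its boundary staying off $S_\mu$. It remains to show that $\iota=1$.

Any tangent of $\mu$ at $0$ satisfies the hypothesis of Theorem \ref{gap}, and its tangent at infinity is again a tangent of $\mu$ at $0$. So $\mu_{0,s_i}\to\m_{W'}\in\M^*$ for some $s_i\to0$. Let $P$ be the orthogonal projection onto $W'$, let $\mathcal Q\subseteq W'$ be a small cube centred at $0$, and put
\[
S_i=D_{1/s_i}S_\mu\cap\big(\mathcal Q+(W'^\perp\cap B_1(0))\big),\qquad N_i(w)=\#(S_i\cap P^{-1}w).
\]
For large $i$ and almost every $w\in\mathcal Q$ we have $N_i(w)\equiv\iota\pmod 2$. The sets $S_i$ belong to one bounded subanalytic family and converge to $\mathcal Q$.

Off a null set of $\mathcal Q$, the set $S_i$ is locally a union of analytic graphs. Over almost every line parallel to an edge of $\mathcal Q$, these graphs form a bounded number of arcs on which all coordinates are monotone. Since the heights tend to zero, the $L^1$-norms of the gradients, summed over all the graphs, tend to zero. On a graph with gradient $\nabla h$, the density of $\mu_{0,s_i}$ with respect to $\m_{W'}$ is at least $1-C|\nabla h|$. Hence
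\[
\int_{\mathcal Q}N_i\,d\m_{W'}\le\mu_{0,s_i}(S_i)+o(1)=\m_{W'}(\mathcal Q)+o(1).
\]
On the other hand, $\mathcal Q\setminus P(S_i)$ lies within distance $o(1)$ of the boundary of $P(S_i)$, so its measure tends to zero by the third fact. Thus $N_i=1$ on a set of positive measure for large $i$, and $\iota=1$.\qed

\section{Absence of holes implies uniqueness of tangents}\label{s:unique}

We prove the following statement, from which Theorem \ref{positive} will follow by exhaustion.

\begin{theorem}\label{piece}
Let $\phi$ have $m$-density equal to $1$. Let $A$ be a Borel set with $\phi(A)>0$, at each point of which some tangent belongs to $\M^*$. For every $\eta>0$ there are a flat measure $\m_0$ and a subset of $A$ of positive measure at whose points every tangent is within distance $\eta$ of $\m_0$.
\end{theorem}

\subsection{An extremal flat measure}
Let $G=L\times\{0\}$ or $G=L\times\R$ be a complement of some subgroup with flat measure in $\M^*$, and let $\pi_G:\HH^n\to\HH^n/G$ be the quotient map. Contracting the volume form with left-invariant fields that span $G$ gives an invariant measure $|\cdot|$ on $\HH^n/G$. It satisfies $|\pi_G(B_r(x))|=cr^m$.

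For $\m_W\in\M^*$ put $J_G(W)=|\det(V,L)|$, computed with orthonormal bases of $V$ and $L$. If $m=2$ and $W$ is the axis, put $J_G(W)=0$. With a suitable normalisation of $|\cdot|$, the area formula on the regular set gives
\begin{equation}\label{area}
|\pi_G(C)|\le\int_CJ_G(W_x)\,d\nu(x)\qquad\text{for $\nu\in\U(m)$ and compact }C\subseteq S_\nu,
\end{equation}
with equality when $\nu$ is flat.

\begin{lemma}\label{exposed}
Let $\mathcal G\subseteq\M(m)$ be compact and meet $\M^*$. There are $\m_{W_0}\in\mathcal G\cap\M^*$, finitely many complements $G_i$ of $W_0$, and $c_i>0$, such that $\mathcal J:=\sum_ic_iJ_{G_i}$ is at most $1$ on $\mathcal G$. Equality holds at $W_0$ and at no more than one other element of $\mathcal G$.
\end{lemma}

\begin{proof}
If $m\le2$, take any horizontal $W_0$ in $\mathcal G$ and the single complement $V_0^\perp\times\R$.

Let $m\ge n+2$. Then $V$ has codimension $l=2n+2-m\le n$; denote by $V^\omega$ its symplectic orthogonal. We claim that a nonzero vector $e$ lies in an isotropic complement $L$ of $V$ if and only if $e\notin V\cup V^\omega$.

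The condition is necessary, because $e\in L\cap V^\omega$ gives $L+V\subseteq e^\omega$. For $l=1$ it is clearly sufficient. For $l>1$, the image of $V\cap e^\omega$ in the symplectic space $e^\omega/\R e$ has codimension $l-1$. By induction it has an isotropic complement, since a vector space is not the union of two proper subspaces. The preimage of this complement is the required $L$.

So the numbers $J_G(W)$, as $G$ varies, are not all zero and determine $V\cup V^\omega$. They determine $V$ up to two possibilities, a fact that appears in the language of Rumin currents in D.~Vittone's work \cite{V}. The functions $J_G^2$ span a finite-dimensional space. Choose $G_1,\dots,G_N$ giving a basis, so that $W\mapsto(J_{G_i}(W))_i$ is at most two-to-one and never zero.

The support function of the image of $\mathcal G$ is differentiable at some $c$ with positive entries. For this $c$, the function $\sum c_iJ_{G_i}$ is maximised over a single point of the image. Let $W_0$ be a maximiser, discard the indices with $J_{G_i}(W_0)=0$, and normalise. Discarding indices preserves the maximum and creates no new maximisers.
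\end{proof}

\subsection{Proof of Theorem \ref{piece}}
Let $\mathcal K\subseteq\U(m)$ be the smallest closed set that contains $\Tan_m(\phi,x)$ for almost every $x\in A$. By Proposition \ref{known} it is invariant under $\nu\mapsto\nu_{y,r}$, $y\in S_\nu$. Apply Lemma \ref{exposed} to $\mathcal K\cap\M(m)$, and write $\m_0=\m_{W_0}$ and $\pi_i=\pi_{G_i}$.

For $\nu\in\mathcal K$ we have $\mathcal J(W_x)\le1$ at all regular points. If equality holds on a set of positive measure, then $W_x$ is constant on an open set, by analyticity. Proposition \ref{local}(b) then shows that $\nu$ is one of the maximisers. Using this and Theorems \ref{gap} and \ref{noholes}, fix $\eps\le\eta$ so small that:
\begin{itemize}
\item[(A)] if $\nu\in\mathcal K$ and $\dd(\nu,\m_0)=\eps$, then $\mathcal J(W_x)<1$ for $\nu$-almost every $x$;
\item[(B)] if $\nu\in\U(m)$, $y\in S_\nu$ and $\dd(\nu_{y,s},\m_0)\le\eps$ for all large $s$, then $S_\nu$ meets every coset of every $G_i$.
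\end{itemize}
Suppose that the conclusion of the theorem fails for this $\m_0$.

\emph{Step 1: stopping scales.} By minimality of $\mathcal K$, for each $j$ a subset of $A$ of positive measure has a tangent within $1/j$ of $\m_0$. Apply Egorov's theorem on this subset and blow up at a density point. We obtain blowups $\phi^j\to\m_0$ and compact sets $E^j\subseteq B_3(0)$, which are rescaled subsets of $A$, such that
\begin{equation}\label{good}
\phi^j(B_3(0)\setminus E^j)\to0,\qquad\sup\{\dd(\phi^j_{x,r},\mathcal K):x\in E^j,\ r\le1\}\to0 .
\end{equation}
From now on we omit $j$, and $o(1)$ refers to $j\to\infty$. By \eqref{good}, $\phi(B_r(x))=(1+o(1))r^m$ uniformly for $x\in E$ and $r\le1$. Hence $E$ converges to $W_0\cap B_3(0)$. For $x\in E$ and $y\in\HH^n$ define
\[
r(x)=\inf\{r>0:\dd(\phi_{x,s},\m_0)\le\eps\text{ for all }s\in[r,1]\},\qquad
\delta(y)=\min_{x\in E}\big(r(x)+d(x,y)\big).
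\]
The minimum exists because $r(\cdot)$ is lower semicontinuous. The function $\delta$ is $1$-Lipschitz, and $\delta\le r=o(1)$ on $E$. If $r(x)>0$, then $\dd(\phi_{x,r(x)},\m_0)=\eps$.

At points of $Z=\{\delta=0\}\subseteq E$ all tangents are within $\eps$ of $\m_0$, so $\phi(Z)=0$ by our assumption. Covering the compact set $Z$ by small balls, we also get $|\pi_i(Z)|=0$.

\emph{Step 2: almost all cosets come very close to $E$.} Fix $i$, and regard $w\in\pi_i(W_0\cap B_1(0))$ as a coset of $G_i$. Choose measurably a point $x_i(w)\in E$ nearest to $w$, at distance $h(w)$. Uniformly in $w$ we have $h(w)=o(1)$ and $\|x_i(w)\|\le1+o(1)$.

We claim that for each $\kappa>0$ there is $R$ such that, for $j\ge R$,
\begin{equation}\label{hole}
h(w)>\kappa\,\delta(x_i(w))\quad\Longrightarrow\quad\phi\big(B_{Rh(w)}(x_i(w))\setminus E\big)\ge h(w)^m/R .
\end{equation}
Otherwise take counterexamples with $R\to\infty$, and rescale by $h(w)$ about $x_i(w)$. The measures subconverge to some $\nu\in\mathcal K$, and every point of $S_\nu$ is a limit of rescaled points of $E$. The cosets therefore subconverge to a coset of $G_i$ at distance at least $1$ from $S_\nu$. But the definition of $\delta$ provides $y\in S_\nu$ with $\dd(\nu_{y,s},\m_0)\le\eps$ for all $s>1/\kappa$. This contradicts (B).

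By \eqref{hole} and the $5r$-covering lemma, the cosets with $h(w)>\kappa\,\delta(x_i(w))$ have measure at most $CR^{m+1}\phi(B_3(0)\setminus E)=o(1)$. This remains $o(1)$ if $\kappa=\kappa_j\to0$ slowly enough. Let $\Omega_i$ be the set of the other cosets, and define
\[
\lambda(B)=\sum_ic_i\,|\{w\in\Omega_i:x_i(w)\in B\}| .
\]
Then $\lambda(\HH^n)\to\mathcal J(W_0)=1$. Since $|\pi_i(Z)|=0$, the measure $\lambda$ is concentrated on $E_1:=(E\cap B_{1+o(1)}(0))\setminus Z$.

\emph{Step 3: comparison of $\lambda$ with $\phi$.} Take $x\in E$ and $0<\varrho\le1$ with $\varrho\ge\delta(x)/100$, both depending on $j$. On $B_{R\varrho}(x)$ we have $\delta\le(R+100)\varrho$. So the $\lambda$-measure of a subset of this ball is at most $\sum_ic_i|\pi_i(B')|$, where $B'$ is the $o(\varrho)$-neighbourhood of its intersection with $E$.

Along a subsequence, $\phi_{x,\varrho}\to\nu\in\mathcal K$ and $\lambda_{x,\varrho}\to\lambda_\infty$, and the rescaled sets $E$ accumulate only on $S_\nu$. For compact $C$, continuity from above of the measures $|\cdot|$ and \eqref{area} give
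\[
\lambda_\infty(C)\le\sum_ic_i|\pi_i(C\cap S_\nu)|\le\int_C\mathcal J(W_y)\,d\nu(y).
\]
By compactness this has two consequences, both uniform in $x\in E\setminus Z$. First, if $\varrho=\delta(x)/100$ and $\chi\ge0$ is $C/\varrho$-Lipschitz with support in $B_{2\varrho}(x)$, then
\begin{equation}\label{weak}
\int\chi\,d\lambda\le\int\chi\,d\phi+o(1)\varrho^m .
\end{equation}
Second, by (A), there is $c>0$ such that for large $j$ the function $\psi_x=(1-d(x,\cdot)/r(x))_+$ satisfies
\begin{equation}\label{strict}
\int\psi_x\,d\lambda\le\int\psi_x\,d\phi-c\,r(x)^m .
\end{equation}

\emph{Step 4: summation.} Choose disjoint balls $B_{r(x)}(x)$, with $x$ in a countable set $X\subseteq E_1\cap B_{1/2}(0)$, whose fivefold enlargements cover $E_1\cap B_{1/2}(0)$. Since $\phi(Z)=0$, we have $\sum_Xr(x)^m\ge c'>0$ with $c'$ independent of $j$. Put $g=1-\sum_X\psi_x\in[0,1]$.

Next choose $y_l\in E_1$ and $\varrho_l=\delta(y_l)/100$ such that the balls $B_{\varrho_l/5}(y_l)$ are disjoint and the balls $B_{\varrho_l}(y_l)$ cover $E_1$. Then $\sum\varrho_l^m\le C$. As $\delta$ is $1$-Lipschitz, the balls $B_{2\varrho_l}(y_l)$ have bounded overlap, and those that meet have comparable radii. So there are $C/\varrho_l$-Lipschitz functions $\chi_l\ge0$ supported in them, with $\sum\chi_l\le1$ everywhere and $\sum\chi_l=1$ on $E_1$.

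If $B_{r(x)}(x)$ meets $B_{2\varrho_l}(y_l)$, then $100\varrho_l\le2r(x)+2\varrho_l$. Hence $g\chi_l$ is $C/\varrho_l$-Lipschitz. By \eqref{weak} and \eqref{strict},
\[
1-o(1)=\sum_{x\in X}\int\psi_x\,d\lambda+\sum_l\int g\chi_l\,d\lambda
\le\phi(B_{1+o(1)}(0))-cc'+o(1)=1-cc'+o(1).
\]
This contradiction proves the theorem.\qed

\section{Tangents may rotate in the intermediate dimensions}\label{s:example}

This section contains the proof of Theorem \ref{negative}. The main case is $n=2$, $m=3$.

\subsection{An area-preserving corrugation}
Write $p=(s,\tau)$ for points of $I^2=[0,1]^2$. A smooth injective map $\Gamma=(z,t):I^2\to\HH^2$ is \emph{adapted} if
\[
\theta(\partial_s\Gamma)=0,\qquad a:=|\partial_sz|>0,\qquad b:=\theta(\partial_\tau\Gamma)>0 .
\]
Its area element is $ab$. Put $\e=\partial_sz/a$ and
\[
M_p(p')=\big(a(p)(s'-s)\,\e(p),\ b(p)(\tau'-\tau)\big)\in\HH^2 .
\]

\begin{lemma}\label{step}
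There is $\alpha_0>0$ with the following property. Given an adapted $\Gamma$ and $0<\alpha\le\alpha_0$, there are $r_0>0$ and adapted maps $\Gamma^\Lambda$, defined for large $\Lambda$, such that:
\begin{itemize}
\item[(i)] $\Gamma^\Lambda\to\Gamma$ and $a^\Lambda b^\Lambda\to ab$ uniformly as $\Lambda\to\infty$;
\item[(ii)] $|\e^\Lambda-\e|\le2\alpha$, and $\e^\Lambda\rightharpoonup(\cos\alpha)\,\e$ weakly in $L^2$;
\item[(iii)] if $|p-p'|\le r_0$ and $\varrho=\|M_p(p')\|$, then, with absolute constants,
\[
\Gamma^\Lambda(p)^{-1}*\Gamma^\Lambda(p')=M_p(p')+\big(O(\alpha\varrho),O(\alpha\varrho^2)\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $N=(-\bar\e_2,\bar\e_1)$, a unit vector orthogonal to $\C\e$. Define $\beta>0$ and $h$ by
\[
2\beta^2=(1-\cos\alpha)\,b,\qquad\beta\,\partial_sh=a\tan\alpha,\qquad h(0,\tau)=0 .
\]
Set
\[
\varphi=\Lambda^2\tau+\Lambda h,\qquad u=\Lambda^{-1}\beta e^{i\varphi}N,\qquad
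\sigma=2\int_0^s\omega(u,\partial_su)\,ds,\qquad\Gamma^\Lambda=\Gamma*(u,\sigma).
\]
For either partial derivative $\partial$, direct computation gives
\begin{gather*}
\theta(\partial\Gamma^\Lambda)=\theta(\partial\Gamma)+\partial\sigma+4\omega(\partial z,u)-2\omega(u,\partial u),\\
\omega(u,\partial u)=\Lambda^{-2}\beta^2\big(\partial\varphi+\omega(N,\partial N)\big).
\end{gather*}
The second formula contains no oscillating factor, so $\sigma=O(\Lambda^{-1})$ in $C^1$. Since $\omega(\partial_sz,u)=0$, we get $\theta(\partial_s\Gamma^\Lambda)=0$. Moreover, up to errors $O(\Lambda^{-1})$,
\[
b^\Lambda=b-2\beta^2=b\cos\alpha,\qquad\partial_sz^\Lambda=a\big(\e+i\tan\alpha\,e^{i\varphi}N\big),\qquad a^\Lambda=a/\cos\alpha .
\]
As $e^{i\varphi}\rightharpoonup0$, this proves (i) and (ii).

For (iii), take $r_0$ small in terms of $\Gamma$ and $\alpha$, and $\Lambda$ large. We go from $p$ to $p'$ first in the variable $s$ and then in $\tau$. The first arc is horizontal with velocity $a(p)(\e(p)+O(\alpha))$. Its displacement is
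\[
\big(a(p)(s'-s)\e(p)+O(\alpha\varrho),\ O(\alpha\varrho^2)\big).
\]
On the second arc, let $\zeta=\Delta z+\Delta u$ be the increment of $z^\Lambda$. We have $|u|=\beta/\Lambda$, $|\partial_\tau u|\le2\Lambda\beta$ and $\beta^2\le\alpha^2b/4$. Hence $|\Delta u|^2\le C\alpha^2b(p)|\tau'-\tau|$, and $\zeta=O(\alpha\varrho)$.

The vertical displacement on this arc is $\int b^\Lambda d\tau+2\int\omega(\zeta,d\zeta)$. In the last integral, the term $\omega(\Delta u,du)$ contributes $O(\alpha^2b(p)|\tau'-\tau|)$. The terms involving $z$ contribute at most $C_\Gamma(r_0+\Lambda^{-1})|\tau'-\tau|$, after an integration by parts in $\omega(\Delta z,du)$. So the vertical displacement is $b(p)(\tau'-\tau)(1+O(\alpha))$. Multiplying the two displacements gives (iii).

Finally, for $\alpha_0$ small, $\Gamma^\Lambda$ is injective by (iii) and the uniform convergence in (i).
\end{proof}

\subsection{Proof of Theorem \ref{negative}}
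Let $\alpha_i=\alpha_0/\sqrt i$, so that $\alpha_i\to0$ and $\prod\cos\alpha_i=0$. Fix a dense sequence $(\psi_l)$ in $L^2(I^2;\C^2)$. Start from $\Gamma_1(s,\tau)=((s,0),\tau)$ and $t_0=1$.

Given $\Gamma_i$, with data $a_i,b_i,\e_i,M^i$, let $r_i\le1/i$ be a radius provided by Lemma \ref{step} for $\alpha_i$. Choose $0<t_i\le t_{i-1}/2$ so small that
\begin{equation}\label{near}
\|M^i_p(p')\|\le it_i\quad\text{or}\quad d(\Gamma_i(p),\Gamma_i(p'))\le(i+4)t_i\qquad\Longrightarrow\qquad|p-p'|\le r_i .
\end{equation}
Then let $\Gamma_{i+1}=\Gamma_i^\Lambda$, with $\Lambda$ so large that
\begin{gather*}
\sup d(\Gamma_{i+1},\Gamma_i)\le t_i/i,\qquad\sup\Big|\log\frac{a_{i+1}b_{i+1}}{a_ib_i}\Big|\le2^{-i},\\
\Big|\int\langle\e_{i+1}-\cos\alpha_i\,\e_i,\psi_l\rangle\Big|\le2^{-i}\quad\text{for }l\le i .
\end{gather*}
The maps converge uniformly to some $\Gamma_\infty$, with $d(\Gamma_\infty,\Gamma_i)\le2t_i/i$. The functions $a_ib_i$ converge uniformly to a continuous $g>0$. Since $\prod\cos\alpha_i=0$, the last condition gives $\e_i\rightharpoonup0$ in $L^2$.

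Let $c$ be the constant with $\m_{\R\e\times\R}=c\,dv\,dt$, and let $\phi$ be the image of $cg\,ds\,d\tau$ under $\Gamma_\infty$. Fix an interior point $p$ of $I^2$ and put $x=\Gamma_\infty(p)$. Let $r\to0$, and choose $i$ with $t_{i+1}\le r\le t_i$. Compare the two maps
\[
p'\mapsto D_{1/r}\big(x^{-1}*\Gamma_\infty(p')\big),\qquad p'\mapsto D_{1/r}M^i_p(p').
\]
If either takes a value in a fixed ball, then $|p-p'|\le r_i$ for large $i$, by \eqref{near}. Lemma \ref{step}(iii) and the bound $d(\Gamma_\infty,\Gamma_{i+1})=o(r)$ then show that the two values differ by $o(1)$, uniformly. The second map sends $r^{-3}c\,a_i(p)b_i(p)\,ds\,d\tau$ to the flat measure of $\R\e_i(p)\times\R$. Therefore
\[
\dd\big(\phi_{x,r},\m_{\R\e_i(p)\times\R}\big)\to0 .
\]
In particular, all tangents at $x$ are flat and $\Theta^3(\phi,x)=1$.

If the tangent at $x$ is unique, the lines $\R\e_i(p)$ converge. Since $|\e_{i+1}-\e_i|\to0$, the unit vectors $\e_i(p)$ converge as well. As $\e_i\rightharpoonup0$, this happens only for $p$ in a null set. This proves the theorem for $n=2$, $m=3$.

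For general $3\le m\le n+1$, we have $m-3\le n-2$. The map $((z,t),y)\mapsto((z,y,0),t)$ embeds the direct product $\HH^2\times\R^{m-3}$ as a homogeneous subgroup of $\HH^n$. The blowups of $\phi\otimes\mathcal L^{m-3}$ are the products of the blowups of $\phi$ with $\mathcal L^{m-3}$. Up to one constant factor, its tangents are the flat measures of the subgroups $(\R\e\oplus\R^{m-3})\times\R$, where $\e$ ranges over the limit points of $\e_i(p)$. A constant multiple of this measure has the required properties.\qed

\section{Conclusions}

\begin{proof}[Proof of Theorem \ref{positive}]
Restrict $\phi$ to a set on which $\Theta^m$ and its inverse are bounded, and divide by $\Theta^m$. By Lebesgue differentiation, this reduces the theorem to measures of density $1$.

Let $A^*$ be the set of points with a tangent in $\M^*$. By Theorem \ref{piece} and exhaustion, for every $\eta>0$ and almost every $x\in A^*$ the set $\Tan_m(\phi,x)$ lies within $\eta$ of a single flat measure. So it is a singleton, and its element is flat.

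By Proposition \ref{known}(iii), for almost every $x$ the set $\Tan_m(\phi,x)$ contains $\m_{W_y}$ for each regular point $y$ of each of its elements. If $m\ne2$, it follows that $A^*$ has full measure. If $m=2$, then at almost every $x\notin A^*$ all these subgroups $W_y$ are vertical. By Proposition \ref{local}(c), the only tangent at $x$ is the flat measure of the axis.
\end{proof}

Theorems \ref{positive} and \ref{negative} together give Theorem \ref{main}.

One question is not answered here. For $3\le m\le n+1$ rectifiability fails, but we do not know whether the tangents of a measure with $m$-density must still be flat almost everywhere.

\appendix
\section{Expansions of the area at regular points}\label{app}

We prove Proposition \ref{local}. In each case it suffices to find a relatively open piece of a coset of an $m$-dimensional homogeneous subgroup in $S_\mu$. We translate the regular point under consideration to the origin, and call $M$ its stratum.

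\subsection{Proof of (a)}
The map $z$ immerses $M$ in $\C^n$; let $A$ be its second fundamental form at $0$. Along the unit-speed geodesic with initial velocity $e$,
\[
|z|^2=s^2-\tfrac1{12}|A(e,e)|^2s^4+O(s^5),\qquad t=\tfrac13\,\omega(e,A(e,e))\,s^3+O(s^4).
\]
Since $\frac16-\frac19=\frac1{18}$, we have $\|(z,t)\|^4\le s^4-\frac1{18}|A(e,e)|^2s^6+O(s^7)$. So $B_r(0)$ contains this geodesic up to length $r+\frac1{72}|A(e,e)|^2r^3-O(r^4)$. As the metric is flat, $\mu(B_r(0))>r^m$ for small $r$ unless $A=0$. Hence $A$ vanishes on the whole piece, which is therefore locally a coset of a horizontal subgroup.

\subsection{Proof of (b)}
The left-invariant horizontal fields with directions in $V=V_x$ are tangent to $M$. This settles the horizontal case. In the vertical case it suffices to show that $\partial_t$ is tangent to $M$. If $\omega|_V\ne0$, this follows by taking brackets.

Otherwise $V$ is Lagrangian, because $m\ge n+2$. Near $0$, the stratum $M$ consists of the points
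\[
(u(s),s)*(v,0)=\big(u(s)+v,\ s+2\omega(u(s),v)\big),\qquad u(s)\in V^\perp,\quad u(0)=0 .
\]
With $\xi=\omega(u'(s),v)$ we have $\theta(\partial_s)=1+4\xi$ and $\partial t/\partial s=1+2\xi$. In the coordinates $(v,t)\in W$, the density of $\mu$ with respect to $\m_W$ on $B_r(0)$ is therefore
\[
\frac{1+4\xi}{1+2\xi}=1+2\omega(u'(0),v)-4\omega(u'(0),v)^2+O(r^3).
\]
The coordinates of $M\cap B_r(0)$ lie in $W\cap B_r(0)$. Hence $r^m\le r^m(1-c|u'(0)|^2r^2+O(r^3))$ with $c>0$. So $u'(0)=0$, which says that $\partial_t$ is tangent to $M$ at the chosen point.

\subsection{Proof of (c)}
Near the given point, $S_\mu$ is an analytic arc $\gamma=(z,t)$. Parametrise it so that $\theta(\gamma')=1$; then $\mu=ds/2$.

\emph{Step 1: $d(\gamma(s),\gamma(s'))^2=|s-s'|$.} The function $\Delta=\operatorname{sgn}(s'-s)\,d(\gamma(s),\gamma(s'))^2$ is analytic near the diagonal. We can invert it as $s'=s+\Delta+E(s,\Delta)$, with $E$ analytic and $E=O(\Delta^2)$. Uniformity says that $E$ is even in $\Delta$. Antisymmetry of $\Delta$ gives $E(s,\Delta)+E(s',-\Delta)=0$. If $E_j(s)\Delta^j$ were the first nonzero term of $E$, then $j$ would be even and $2E_j=0$. Hence $E=0$.

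\emph{Step 2: analytic continuation.} Equip $\C^{n+2}$ with the Hermitian form
\[
[(\zeta,z,w),(\zeta',z',w')]=2z\cdot\bar z'-w\bar\zeta'-\zeta\bar w',
\]
which has exactly one negative square. Put $\xi(s)=(1,z(s),|z(s)|^2+it(s))$. Then $|[\xi(s),\xi(s')]|=d(\gamma(s),\gamma(s'))^2$. The span $H$ of the vectors $\xi(s)$ contains a negative vector, so the form is nondegenerate on $H$. We shall use that a nonzero vector orthogonal to a negative one is positive, and that orthogonal null vectors are parallel.

The rank-one operators $X(s)=[\,\cdot\,,\xi(s)]\,\xi(s)$ on $H$ satisfy $\tr X(s)X(s')=(s-s')^2$. For an operator $X$ on $H$, let $\Psi X$ be the function $s'\mapsto\tr XX(s')$. If $X=[\,\cdot\,,q]\,p\ne0$, then $\Psi X=[p,\xi(s')]\,[\xi(s'),q]$ is a product of two nonzero analytic functions. By compactness, $|X|\le C|\Psi X|$ for all $X$ of rank at most one.

So on the algebraic set $\{(s,X):\operatorname{rank}X\le1,\ \Psi X=(s-\cdot\,)^2\}$ we have $|X|\le C(1+|s|)^2$, and its fibres over $s\in\C$ are finite. Thus $X(s)$ continues as an algebraic function, on a connected finite branched cover $y\mapsto s(y)$ of $\C$. Let $X^*$ denote the adjoint for the form. By continuation,
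\begin{equation}\label{traces}
\tr X(y)X(y')=(s(y)-s(y'))^2,\qquad\tr X(y)X(y')^*=\big(s(y)-\overline{s(y')}\big)^2 .
\end{equation}
Write locally $X=[\,\cdot\,,q]\,p$, with $p$ holomorphic and $q$ antiholomorphic. Taking $y'=y$ gives
\begin{equation}\label{signs}
[p,q]=0,\qquad[p,p]\,[q,q]=-4(\im s)^2 .
\end{equation}

\emph{Step 3: the continuation is single-valued.} Near the original arc, $p=\xi(s)$ and $q=\xi(\bar s)$. By \eqref{signs}, $[p,p]<0$ on one side of the arc, and hence on the whole adjacent component $\Omega$ of $\{\im s\ne0\}$.

Let $y\in\partial\Omega$ lie over a point that is not a branch value. If $p(y)$ were negative, $q(y)$ would be positive, contradicting \eqref{signs}. So $p(y)$ is null. The negative lines form a ball, into which $p$ maps $\Omega$ holomorphically. Hopf's lemma gives $|[p,p]|\ge c\,|\im s|$ along the inner normal at $y$. By \eqref{signs}, $q(y)$ is also null, and so it is parallel to $p(y)$. Since $\Psi X(y)\ge0$, the operator $X(y)$ is a positive multiple of $[\,\cdot\,,p]\,p$, and it is self-adjoint.

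If two such points $y,y'$ lie over the same $s$, then \eqref{traces} shows that $p(y)$ and $p(y')$ are orthogonal, hence parallel. Since $\Psi X(y)=\Psi X(y')$, we get $X(y)=X(y')$. All the branches of $X$ in $\Omega$ thus have the same boundary values, and they coincide.

So $X$ is a holomorphic function on a half-plane, with self-adjoint boundary values and at most quadratic growth. By Schwarz reflection it is a polynomial of degree at most two. In particular $z$, $|z|^2$, $w=|z|^2+it$ and $|w|^2$ are polynomials in $s$ of degree at most two along the arc. Then $w$ is affine, so $|z|^2$ is affine, and the polynomial $z$ is constant. The arc is therefore a vertical segment.\qed

\end{document}
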